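\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbS}{\mathbb S}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\gb}{\beta}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bnd}{\partial}
\newcommand{\IF}[1]{1_{\{#1\}}}

\begin{document}
\title{The tricritical wetting point of the SOS model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study an SOS interface above an attractive hard wall, with a surface
coupling $K$ between neighbouring contacts. We prove that wetting is continuous
for $K\le K_*$ and of first order for $K>K_*$, and we compute $K_*$ exactly. We
also obtain the tricritical exponents, the prewetting line and, for real heights,
the scaling function of the free energy. The results hold at every temperature in
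dimensions $d\ge3$, for real or integer heights, and at low temperature for
integer heights in $d=2$, where logarithmic corrections appear.
\end{abstract}
\maketitle

\section{Introduction}
An interface above an attractive wall undergoes a wetting transition when entropic
repulsion overcomes the attraction. Chalker \cite{Ch} proved that this happens in
the discrete SOS model. Caputo and Velenik \cite{CV} proved it for the continuous
SOS model in all dimensions and for the 2D Gaussian field, and Velenik \cite{V}
later obtained pathwise estimates for gradient fields in the localized phase. For
the 2D discrete SOS model at low temperature, Lacoin \cite{L} identified the
wetting point and showed that the transition is continuous, with exponent $3$. He
also indicated the corresponding low temperature results for $d\ge3$. The height
of the surface at the wetting point was found in \cite{CGL}.

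In the physical theory, the order of the transition depends on the wall. According
to Nakanishi and Fisher \cite{NF}, wetting is continuous when the coupling in the
surface layer is weak, and of first order when it is strong. The two regimes meet
at a tricritical point, and in the second one a line of prewetting transitions
extends away from bulk coexistence. This picture comes from Landau theory and is
supported by simulations of the 3D Ising model \cite{BL}. It cannot be tested on
the planar Ising model, where wetting is continuous for every finite surface
coupling \cite{WAI}. As far as we know, it has not been established for any
short-range interface model in dimension $d\ge2$. Tricritical points are hard to
control in the bulk as well; see \cite{GKP} for an existence theorem in the
Blume--Capel model.

We establish this phase diagram for the SOS models of \cite{Ch,CV} with a surface
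coupling added. There is exactly one tricritical point, and its position is given
by an elementary formula. The proof yields an equation of state of Landau type,
whose three terms come from spikes touching the wall at one, two and three sites.
The coefficients are computed from an exact sum rule, and the densities of spikes
are estimated by reflection positivity.

\section{Results}
Let $\bbS=\bbR$ or $\bbZ$, and let $\dd s$ be the Lebesgue or the counting measure
on $\bbS$. For a field $\phi\ge0$ on a cube $\Lambda_N\subset\bbZ^d$ of side $N$,
let $A=\{x\in\Lambda_N:\phi_x=0\}$ be the contact set, and let $n_2(A)$ be the
number of edges with both ends in $A$. Setting $\phi=0$ outside $\Lambda_N$, we
define
\begin{align*}
H_N(\phi)&=\gb\sum_{\langle x,y\rangle}|\phi_x-\phi_y|-Kn_2(A)+\gl\sum_x\phi_x\,,\\
Z_N&=\int e^{-H_N(\phi)}\prod_{x\in\Lambda_N}
\bigl(\IF{\phi_x>0}\dd\phi_x+\gep\,\delta_0(\mathrm d\phi_x)\bigr)\,.
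\end{align*}
Here $\gep>0$ is the pinning strength, $K\ge0$ is the surface coupling, and the
field $\gl\ge0$ measures the distance from bulk coexistence. For $K=\gl=0$ these
are the $\delta$-pinning model of \cite{CV} and the model of \cite{Ch,L}. The
discrete model is the SOS limit of a half-space Ising model with horizontal
couplings $J_1$ in the first layer and $J$ elsewhere, with $\gb=2J$ and
$K=4(J_1-J)$. Throughout we assume that
\[
d\ge3\ \text{ and }\ \gb>0\,,\qquad\text{or}\qquad d=2,\ \ \bbS=\bbZ\ \text{ and }\ \gb\ge4\,.
\]

The pressure $f(\gep,K,\gl)=\lim N^{-d}\log Z_N$ is convex in $(\log\gep,K,\gl)$.
The one-sided derivatives $\rho^\pm=\gep\,\partial_\gep^\pm f$ give the density of
contacts. We omit $\gl$ from the notation when it vanishes. Since
\begin{equation}\label{compare}
f(\gep,0)\le f(\gep,K)\le f(\gep e^{dK},0)\,,
\end{equation}
the limit $f_0=f(0+,K)$ does not depend on $K$. The excess free energy and the
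wetting point are
\[
F(\gep,K)=f(\gep,K)-f_0\,,\qquad \gep_w(K)=\inf\{\gep:F(\gep,K)>0\}\,.
\]
Define $(\gep_*,K_*)$ by
\begin{align*}
\gep_*&=\frac1{2d\gb}\,,& e^{K_*}&=\frac{2d}{2d-1}&&(\bbS=\bbR)\,,\\
\gep_*&=\frac1{1-e^{-2d\gb}}\,,& e^{K_*}&=\frac{1-e^{-4d\gb}}{1-e^{-(4d-2)\gb}}&&(\bbS=\bbZ)\,.
\end{align*}
Put $p=d/(d-1)$. Let $\ell(s)=1+|\log s|$ if $d=2$, and $\ell(s)=1$ if $d\ge3$. We
write $X\asymp Y$ if $X/Y$ lies between two positive constants. Constants $c,C$ may
always depend on $d$ and $\gb$.

\begin{thm}\label{main}
\begin{enumerate}
\item If $K\le K_*$, then $\gep_w(K)=\gep_*$ and the transition is continuous:
$\rho^+(\gep_*,K)=0$. For fixed $K$, as $t\downarrow0$,
\[
\rho^\pm(\gep_*+t,K)\asymp
\begin{cases} t^{p}&\text{if }K<K_*\,,\\ (t/\ell(t))^{p/2}&\text{if }K=K_*\,.\end{cases}
\]
\item If $K>K_*$, then $0<\gep_w(K)<\gep_*$ and the transition is of first order:
$\rho^+(\gep_w(K),K)>0$. As $\delta=K-K_*\downarrow0$,
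\[
\gep_*-\gep_w(K)\asymp\delta^2/\ell(\delta)\,,\qquad
\rho^+(\gep_w(K),K)\asymp(\delta/\ell(\delta))^{p}\,.
\]
\item Fix $K>K_*$. For all small $\gl>0$ there is a prewetting point
$\gep_{pw}(\gl)$, at which $\rho^-\asymp\gl$ and $\rho^+\asymp1$. It satisfies
$\gep_w(K)-\gep_{pw}(\gl)\asymp\gl|\log\gl|$.
\end{enumerate}
\end{thm}

Thus $F$ vanishes with exponent $(2d-1)/(d-1)$ on the critical line, and with
exponent $(3d-2)/(2d-2)$ at the tricritical point. In $d=2$ the two laws are $t^3$
and $t^2/|\log t|$.

Theorem \ref{main} follows from an equation of state. Its coefficients are
\begin{align*}
a&=\gep^{-1}-2d\gb+\gl\,,& b&=2\gb-2\gep^{-1}(1-e^{-K})&&(\bbS=\bbR)\,,\\
a&=\log(\gep^{-1}+e^{\gl-2d\gb})\,,& b&=\log\bigl(q^2e^{2\gb}+(1-q^2)e^{-K}\bigr)&&(\bbS=\bbZ)\,,
\end{align*}
where $q/(1-q)=\gep e^{\gl-2d\gb}$. At $\gl=0$, the point $(\gep_*,K_*)$ is the
solution of $a=b=0$. Call $(\gep,K,\gl)$ \emph{regular} if $K>0$, $0<\gl<1$ and $f$
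is differentiable there. At such a point $\rho=\rho^\pm$, and $h=-\partial_\gl f$
is the mean height.

\begin{thm}\label{eos}
Let $(\gep,K)$ range over a compact subset of $(0,\infty)\times[0,\infty)$, and put
$u=\rho^{1/p}$. Uniformly over regular points,
\begin{equation}\label{densities}
\rho\asymp e^{-2d\gb h}\,,\qquad \partial_Kf\asymp\rho u\,,
\end{equation}
and there are $\alpha_1,\alpha_2\in[c,C]$ and $\alpha_3\in[cK^2,C]$, depending on
the point, such that
\begin{equation}\label{state}
\gl/\rho=\alpha_1a+\alpha_2\,b\,u+\alpha_3\,\ell(u)\,u^2\,.
\end{equation}
\end{thm}

For real heights the Landau description becomes exact at the tricritical point.

\begin{thm}\label{scaling}
Let $\bbS=\bbR$ and $d\ge3$. There are $c_1,c_2>0$ such that, for all
$\tau,\sigma\in\bbR$,
\[
\lim_{s\downarrow0}s^{-(p+2)}F(\gep_*e^{s^2\tau},K_*+s\sigma)
=\max_{r\ge0}\bigl(\tau r^p+c_1\sigma r^{p+1}-c_2r^{p+2}\bigr)\,.
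\]
Moreover $\delta^{-2}\log\bigl(\gep_*/\gep_w(K_*+\delta)\bigr)\to c_1^2/(4c_2)$ as
$\delta\downarrow0$.
\end{thm}

\noindent{\bf Remark:} 1. For $\bbS=\bbZ$, $d=2$ and $K=0$, the first part of
Theorem \ref{main} is due to Lacoin. We owe to \cite{L} the idea of cutting the
surface at a level and sorting the contacts by cluster size. The number $K_*$
occurs there as the entropic penalty of a pair of contacts. The comparison of a
surface with its vertical translate goes back to \cite{Ch,CV}. Lemma \ref{dom} is
a form of Gaussian domination \cite{FSS}. Bounds of this kind were applied to the
free SOS model in \cite{BFL}, and reflection positivity was applied to wetting in
\cite{V}. The law $\gl|\log\gl|$ was predicted in \cite{HS}.\\
2. The cases $d=2$, $\gb<4$ and $d=2$, $\bbS=\bbR$ are not covered. The sum rule of
Lemma \ref{sumrule} remains true there. However, roughness should change the
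exponents, and may move the tricritical point beyond $K_*$.

\section{Proof of Theorem \ref{main}}
We first record some properties of $f$. Keeping only the edges of a spanning
forest rooted outside $\Lambda_N$ gives $Z_N\le C^{N^d}$. Setting $\phi=0$ on a grid
gives superadditivity, so $f$ exists and
\[
f=\sup_N\,(N+1)^{-d}\log\bigl(\gep^{(N+1)^d-N^d}Z_N\bigr)\,.
\]
In particular $f$ is lower semicontinuous. It is also convex, nonincreasing in
$\gl$, and Lipschitz in $(\log\gep,K)$, so it is continuous, including at $\gl=0$.

In this section we assume Theorem \ref{eos}. Regular points are dense, and
derivatives of convex functions converge wherever the limit is differentiable.
Hence, for $K\ge0$ and $0\le\gl<1$, each of $\rho^\pm(\gep,K,\gl)$ is a limit of
values of $\rho$ at regular points tending to $(\gep,K,\gl)$. Passing to the limit
in Theorem \ref{eos} gives the following.
\begin{enumerate}
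\item[(i)] Equation \eqref{state} holds for $\rho=\rho^\pm$ whenever this value is
positive. If $\rho^+$ or $\rho^-$ vanishes, then $\gl=0$ and $a\ge0$.
\item[(ii)] At $\gl=0$, $\partial_KF\asymp\rho u$ wherever $F$ is differentiable.
\item[(iii)] For $\gl>0$, $c\rho^-\le e^{2d\gb\,\partial_\gl f}\le C\rho^+$ wherever
$\partial_\gl f$ exists.
\end{enumerate}
Note also that $a$ and $b$ are smooth, that $a$ does not depend on $K$, and that
$\partial_\gep a<0$ and $\partial_Kb<0$.

\medskip\noindent\emph{The continuous transition.}
Let $K\le K_*$ and $\gl=0$. At $\gep_*$ we have $a=0$ and $b\ge0$, with $b>0$ unless
$K=K_*$. The right side of \eqref{state} is then positive for all $u>0$, so
$\rho^+(\gep_*,K)=0$. For $\gep=\gep_*+t>\gep_*$ we have $a<0$, so $\rho^\pm>0$ by
(i). Thus $\gep_w(K)=\gep_*$. As $t\downarrow0$ we have $u\to0$ and
\[
\alpha_2bu+\alpha_3\ell(u)u^2\asymp t\,.
\]
If $K<K_*$, then $b\asymp1$, and so $u\asymp t$. If $K=K_*$, then $b=O(t)$, and so
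$\ell(u)u^2\asymp t$. This proves (1).

\medskip\noindent\emph{The first order transition.}
Let $K=K_*+\delta$ with $\delta>0$ small, and put $u_\delta=\delta/\ell(\delta)$.
Suppose $K'\in[K-\delta/2,K]$ and $\gep>\gep_*$ is close enough to $\gep_*$. Then
$a<0$ and $-b\asymp\delta$ at $(\gep,K')$. By (i), $\rho^\pm>0$ and
$\ell(u)u\ge c\delta$, that is, $u\ge cu_\delta$. Integrate (ii) over $K'$, for
almost every such $\gep$, and let $\gep\downarrow\gep_*$. This gives the first of
the two bounds
\begin{equation}\label{atstar}
F(\gep_*,K)\ge c\,\delta\,u_\delta^{p+1}\,,\qquad \rho^+(\gep_*,K)\le Cu_\delta^p\,.
\end{equation}
The second follows from \eqref{state} with $a=0$.

Since $F$ is nondecreasing in $K$, it follows that $\gep_w(K)<\gep_*$ for
\emph{every} $K>K_*$. Also $\gep_w(K)\ge\gep_*e^{-dK}$, by \eqref{compare} and (1).
For $\gep>\gep_w(K)$ the density is positive, and \eqref{state} gives
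\begin{equation}\label{gap}
a\le C|b|u\,.
\end{equation}
Since $a>0$ at $\gep_w(K)$, letting $\gep\downarrow\gep_w(K)$ shows that
$\rho^+(\gep_w(K),K)>0$.

For small $\delta$, write $t=\gep_*-\gep_w(K)$ and $u=\rho^+(\gep_w(K),K)^{1/p}$. We
have $F(\gep_*,K)\le Ct\rho^+(\gep_*,K)$, so \eqref{atstar} gives
$t\ge c\delta u_\delta$. It also gives $u\le Cu_\delta$. By \eqref{gap},
$t\le C(\delta+t)u$, and hence $t\le C\delta u$. Therefore $u\asymp u_\delta$ and
$t\asymp\delta u_\delta$, which proves (2).

\medskip\noindent\emph{Prewetting.}
Fix $K>K_*$ and $\gep_1<\gep_w<\gep_2<\gep_*$. On $[\gep_1,\gep_2]$ we have $a\ge c$.
By (i), each value of $\rho^\pm$ on this interval is either $\asymp\gl$ or at least
$c$. As $\gl\downarrow0$, convexity shows that $\rho^\pm$ tends to $0$ at $\gep_1$
and stays bounded below at $\gep_2$. So for small $\gl$ the density jumps from one
range to the other at some $\gep_{pw}(\gl)\in(\gep_1,\gep_2)$.

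Integrating (iii) gives $f(\gep_1,K,\gl)=f_0-\gl|\log\gl|/(2d\gb)+O(\gl)$. For
$\gep\in(\gep_w,\gep_2]$ we have
$\liminf_{\gl\downarrow0}\rho^-(\gep,K,\gl)\ge\rho^+(\gep_w,K)>0$. Since
$-\partial_\gl f$ is nonincreasing in $\gl$, (iii) bounds it uniformly over these
$\gep$. Hence $f(\gep_w,K,\gl)=f_0+O(\gl)$, and
\[
\int_{\gep_1}^{\gep_w}\rho^+(\gep,K,\gl)\,\frac{\mathrm d\gep}{\gep}
=\frac{\gl|\log\gl|}{2d\gb}+O(\gl)\,.
\]
The integrand is $O(\gl)$ below $\gep_{pw}$ and of order $1$ above it. This proves
(3).\qed

\section{Proof of Theorem \ref{eos}}
Fix a regular point. Let $\mu_N$ be the Gibbs measure with the same weights on the
torus $T=(\bbZ/N\bbZ)^d$, with $N$ even. For an oriented edge $e=(x_e,y_e)$ put
$\nabla_e\phi=\phi_{y_e}-\phi_{x_e}$. Let $\bnd B$ be the set of edges leaving $B$,
oriented outwards. In events of the form $\{\phi_B=\eta\}$, it is understood that
$\eta\equiv0$ when $\bbS=\bbR$.

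Given the field outside $B\subsetneq T$, the partition function in $B$ is at most
$C^{|B|}$, again by the spanning forest bound. Jensen's inequality then gives
\begin{equation}\label{lower}
\mu_N(\phi_B=\eta)\ge C^{-|B|}\exp\Bigl(-\gl\sum_{x\in B}\eta_x
-\gb\sum_{e\subset B}|\nabla_e\eta|
-\gb\sum_{e\in\bnd B}\mu_N(|\phi_{y_e}-\eta_{x_e}|)\Bigr).
\end{equation}
Comparing the partition functions at $\gl$ and $\gl/2$ gives
$\limsup_N\gl\mu_N(\phi_0)\le C$. Apply \eqref{lower} with $\eta\equiv0$ and $B$ the
union of the $d$ coordinate hyperplanes. It shows that the pressure on the torus
also converges to $f$. By differentiability,
\[
\mu_N(\phi_0=0)\to\rho\,,\qquad N^{-d}\mu_N(n_2(A))\to\partial_Kf\,,\qquad
\mu_N(\phi_0)\to h\le C/\gl\,,
\]
and $N^{-d}\sum_x\phi_x\to h$ in probability.

\subsection*{The sum rule}
Let $n_3(A)$ be the number of connected three-point subsets of $A$. Equivalently,
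it is the number of pairs of edges in $A$ with a common endpoint.

\begin{lem}\label{sumrule}
There is a function $D$ with $cK^2n_3(A)\le D(A)\le Cn_3(A)$ such that
\begin{equation}\label{sum}
\gl N^d=\tilde\mu_N\bigl(a|A|+b\,n_2(A)+D(A)\bigr)\,.
\end{equation}
Here $\tilde\mu_N=\mu_N$ if $\bbS=\bbR$. If $\bbS=\bbZ$, then $\tilde\mu_N$ is a
convex combination of $\mu_N$ and the law $\mu_N'$ of $(\phi-1)_+$.
\end{lem}
\begin{proof}
Write $W(A)=\gep^{|A|}e^{Kn_2(A)}$, and note that $|\bnd A|=2d|A|-2n_2(A)$.

Let $\bbS=\bbR$. Let $Y(A)$ be the Lebesgue integral of
$\exp(-\gb\sum|\nabla_e\phi|-\gl\sum\phi_x)$ over the fields that vanish on $A$ and
are positive elsewhere. On $T\setminus A$, subtract from $\phi$ its minimum over
that set, and integrate over the value of the minimum. This gives
\[
\bigl(\gb|\bnd A|+\gl|T\setminus A|\bigr)\,Y(A)=\sum_{x\notin A}Y(A\cup\{x\})\,.
\]
Multiply by $W(A)$ and sum over $A$. With $d_x$ the number of neighbours of $x$ in
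$A$, we get
\[
\mu_N\bigl(\gb|\bnd A|+\gl|T\setminus A|\bigr)
=\gep^{-1}\mu_N\Bigl(\sum_{x\in A}e^{-Kd_x}\Bigr).
\]
This is \eqref{sum} with
\begin{equation}\label{D}
D(A)=\gep^{-1}\sum_{x\in A}\bigl(e^{-Kd_x}-1+d_x(1-e^{-K})\bigr)\,.
\end{equation}
The summand vanishes for $d_x\le1$, equals $(1-e^{-K})^2$ for $d_x=2$, and increases
from there. The bounds on $D$ follow.

Let $\bbS=\bbZ$. The fields $\phi$ with $(\phi-1)_+=\phi'$ are
$\phi=\phi'+1_{T\setminus B}$, where $B$ is a subset of the contact set $A$ of
$\phi'$. They satisfy $\sum|\nabla_e\phi|=\sum|\nabla_e\phi'|+|\bnd B|$. Hence
\[
\frac{\mathrm d\mu_N'}{\mathrm d\mu_N}=e^{g(A)-\gl N^d}\,,\qquad
e^{g(A)}=\frac1{W(A)}\sum_{B\subset A}W(B)\,e^{\gl|B|-\gb|\bnd B|}\,.
\]
Relative entropies are nonnegative, so $\mu_N(g)\le\gl N^d\le\mu_N'(g)$. Thus
$\tilde\mu_N(g)=\gl N^d$ for some convex combination $\tilde\mu_N$.

To compute $g$, let $B$ contain each site of $A$ independently with probability
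$q$. Put $w_e=e^{2\gb-b}$ if $e\subset B$, and $w_e=e^{-K-b}$ otherwise. By the
definitions of $a$, $b$ and $q$, we have $\mathbb Ew_e=1$ and
\[
g(A)=a|A|+b\,n_2(A)+D(A)\,,\qquad D(A)=\log\mathbb E\prod_{e\subset A}w_e\,.
\]
The $w_e$ are positive increasing functions of $B$, and $\mathbb Ew_ew_{e'}\ge1+c$
when $e$ and $e'$ share an endpoint. We can greedily choose at least $n_3(A)/(8d)$
such pairs with no edge in common. Harris' inequality then gives $D(A)\ge cn_3(A)$.
Finally, isolated edges of $A$ factor out of the expectation, and there are at most
$2n_3(A)$ other edges. So $D(A)\le Cn_3(A)$.
\end{proof}

\subsection*{A domination inequality}
Let $k(s)=e^{-\gb|s|}$. Its Fourier transform on $\bbS$ is
$\hat k(\xi)=2\gb/(\gb^2+\xi^2)$ or $\sinh\gb/(\cosh\gb-\cos\xi)$, which is positive
and integrable. For a continuous integrable function $g\ge0$ on $\bbS$, put
$\|g\|_*=\sup|\hat g|/\hat k$.

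\begin{lem}\label{dom}
For any such functions $k_e$,
\[
\mu_N\Bigl(\prod_e\frac{k_e(\nabla_e\phi)}{k(\nabla_e\phi)}\Bigr)\le\prod_e\|k_e\|_*\,.
\]
\end{lem}
\begin{proof}
We may assume $\|k_e\|_*=1$. Consider all ways of assigning to each edge, in place
of $k$, a function from the finite family consisting of $k$ and the
$k_e(\pm\,\cdot)$. Among the assignments with the largest partition function $Z$,
choose one with the fewest edges not carrying $k$. It suffices to show that it has
no such edge.

Suppose it has one, and cut $T$ into two halves by a pair of hyperplanes bisecting
edges, this one included. For each cut edge, write its function as a Fourier
integral, and write its contact weight as $1+(e^K-1)\IF{\phi_x=0}\IF{\phi_y=0}$.
Since $K\ge0$, this expresses $Z$ as $\int\chi\,U\overline V\dd\pi$. Here $\pi$ is a
positive measure built from the factors $\hat k$ and $e^K-1$, we have $|\chi|\le1$,
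and $U$, $V$ are the integrals over the two halves. All integrals converge
absolutely because $\gl>0$.

By Cauchy--Schwarz, $Z^2\le\int|U|^2\dd\pi\int|V|^2\dd\pi$. These two factors are
the partition functions obtained by reflecting one half onto the other and putting
$k$ on all cut edges. So both are maximal. One of them has fewer edges not carrying
$k$ than our assignment, a contradiction.
\end{proof}

We shall use the bounds
\begin{align}
\|g\|_*&\le\coth(\gb/2)\textstyle\sum_sg(s)&&\text{if }\bbS=\bbZ\,,\label{k1}\\
\|e^{-\alpha|s-s_0|}\|_*&\le C(\alpha)&&\text{for }\alpha>0,\ s_0\in\bbR\,,\label{k2}\\
\|e^{vs}k(s)\|_*&\le e^{Cv^2}&&\text{for }|v|\le\gb/2\,.\label{k3}
\end{align}
The first two are immediate from the formulas for $\hat k$. For the third, the
Fourier transform is $\hat k(\xi+iv)$. The real part of its denominator is at least
the denominator of $\hat k(\xi)$ times $1-v^2/\gb^2$ if $\bbS=\bbR$, and times
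$1-(\cosh v-1)/(\cosh\gb-1)$ if $\bbS=\bbZ$.

\subsection*{The probability of a spike}
Call a finite connected set $B\subset\bbZ^d$ \emph{tight} if $|\bnd B'|>|\bnd B|$ for
every finite $B'\supsetneq B$. The complement of a tight set is connected, since
filling a hole shortens the boundary.

\begin{lem}\label{spike}
Let $B$ be tight. There are $c,C>0$, depending only on $B$, $d$ and $\gb$, such that
for all $\eta$ and all $M\ge0$,
\begin{multline*}
\limsup_N\mu_N\Bigl(\phi_B=\eta,\ \sum_{e\in\bnd B}|\phi_{y_e}-h|\ge M\Bigr)\\
\le C\exp\Bigl(-cM-\gb\sum_{e\subset B}|\nabla_e\eta|-\gb\sum_{e\in\bnd B}(h-\eta_{x_e})\Bigr).
\end{multline*}
\end{lem}
\begin{proof}
Put $n=|\bnd B|$ and $\theta=1/(8n)$. Let $\Delta=\{-R,\dots,R\}^d$, where $R$ is a
large constant depending on $B$, $d$ and $\gb$. The set $Q=\Delta\setminus B$ is
connected. Let $m_z$ be the average of $\phi$ over $Q+z$, and put $m=m_0$.

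\smallskip\emph{Step 1.} We claim that for all numbers $a_e\in[1-\theta,1+\theta]$,
\begin{equation}\label{cut}
\sum_{e\in\bnd B}a_e(m-\phi_{y_e})\le(1-2\theta)\sum_{e\subset Q}|\nabla_e\phi|\,.
\end{equation}
By integration over level sets, it is enough to treat $\phi=-1_S$ with
$\emptyset\ne S\subsetneq Q$. Let $i\ge1$ be the number of edges between $S$ and
$Q\setminus S$, and let $j\le n$ be the number of edges between $S$ and $B$. If
$i>j$, the left side is at most $(1+\theta)j\le(1-2\theta)i$.

Suppose $i\le j$. By the isoperimetric inequality in $\Delta$, either $S$ or
$\Delta\setminus S$ has at most $C_0$ points, with $C_0$ independent of $R$. In the
second case the left side is at most $2nC_0/|Q|\le1/2$, and we are done. In the
first case, let $B'$ be the connected component of $B$ in $B\cup S$. It contains $B$
strictly and stays away from the boundary of $\Delta$. Thus
$|\bnd B'|\le n-j+i\le n$, contradicting tightness. This proves \eqref{cut}.

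Choosing $a_e=1\pm\theta$ according to the sign of $m-\phi_{y_e}$, we deduce that
\begin{equation}\label{near}
\sum_{e\in\bnd B}\bigl(h-\phi_{y_e}+\theta|\phi_{y_e}-h|\bigr)
\le(1-2\theta)\sum_{e\subset Q}|\nabla_e\phi|+\max_\pm\,n(1\pm\theta)(h-m)\,.
\end{equation}

\smallskip\emph{Step 2.} Let $\operatorname{Av}_z$ denote the average over those
$z\in T$ for which $\Delta+z$ is disjoint from $\Delta$. Since
$\operatorname{Av}_zm_z\to h$ in probability, we may restrict to the event
$\operatorname{Av}_zm_z\ge h-1$. On it, Jensen's inequality gives
$e^{\kappa(h-m)}\le e^\kappa\operatorname{Av}_ze^{\kappa(m_z-m)}$ for
$\kappa=\gb n(1\pm\theta)$. Define
\[
k_e(s)=\begin{cases}
e^{-2\gb\theta|s|}&\text{if }e\subset Q\,,\\
e^{-\gb\theta|s+\eta_{x_e}-h|/2}&\text{if }e\in\bnd B\,,\\
k(s)\IF{s=\nabla_e\eta}&\text{if }e\subset B\text{ and }\bbS=\bbZ\,,\\
k(s)&\text{otherwise.}
\end{cases}
\]
For $e\in\bnd B$ we have
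$k(\phi_{y_e}-\eta_{x_e})\le e^{-\gb(h-\eta_{x_e})}e^{\gb(h-\phi_{y_e})}$. By
\eqref{near}, the probability in the lemma is therefore at most
\[
C\exp\Bigl(-\frac{\gb\theta M}2-\gb\sum_{e\in\bnd B}(h-\eta_{x_e})\Bigr)\max_{\kappa,z}I+o(1)\,,
\quad
I=\mu_N\Bigl(e^{\kappa(m_z-m)}\prod_e\frac{k_e(\nabla_e\phi)}{k(\nabla_e\phi)}\Bigr).
\]
It remains to prove that, uniformly in $N$ and $z$,
\begin{equation}\label{far}
I\le C\exp\Bigl(-\gb\sum_{e\subset B}|\nabla_e\eta|\Bigr).
\end{equation}

\smallskip\emph{Step 3.} Let $G$ be the mean-zero Green function of the torus. It
satisfies the standard bound $|\nabla G(x)|\le C(1+|x|)^{1-d}$, uniformly in $N$. The
flow $J=\nabla G*(1_{Q+z}-1_Q)/|Q|$ has the properties
\begin{equation}\label{flow}
m_z-m=\sum_eJ_e\nabla_e\phi\ \text{ for all }\phi\,,\qquad |J_e|\le CR^{1-d}\,,\qquad
\sum_eJ_e^2\le C\ \text{ if }d\ge3\,.
\end{equation}
It has no divergence on $B$. So the edges touching $B$ contribute
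$\sum_{e\in\bnd B}J_e\phi_{y_e}$ to the first sum, with $\sum_{e\in\bnd B}J_e=0$. We
rewrite this contribution using gradients along fixed paths in $Q$ joining the
sites $y_e$. We may thus assume that $J$ vanishes on the edges touching $B$, with
the constants in \eqref{flow} depending on $B$ but not on $R$. Choose $R$ so large
that $\kappa|J_e|\le\min(\gb\theta,1/10)$.

Let $d\ge3$. Multiply each $k_e(s)$ by $e^{\kappa J_es}$, and bound the result by
$e^{-\gb\theta|s|}$ when $e\subset Q$. Then \eqref{far} follows from Lemma
\ref{dom}, using \eqref{k1} and \eqref{k2} for the edges in $\Delta$ and \eqref{k3}
for all other edges.

Let $d=2$. Call an edge \emph{active} if $\nabla_e\phi\ne0$ or $e\subset\Delta$.
Split the active edges into clusters, two edges being adjacent if they lie on a
common plaquette. Call a cluster $\gamma$ \emph{relevant} if it has a vertex within
$\ell^\infty$-distance $10|\gamma|+R$ of $\{0,z\}$.

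A cluster $\gamma$ that is not relevant has $|\gamma|<N/20$, and lies in a square of
radius $|\gamma|$ that misses $\Delta$ and $\Delta+z$. The form
$\IF{e\in\gamma}\nabla_e\phi$ sums to zero around every plaquette, so it is the
gradient of a function vanishing outside that square. Applying \eqref{flow} to this
function gives $\sum_{e\in\gamma}J_e\nabla_e\phi=0$. Thus only the union $\Gamma$ of
the relevant clusters contributes to $m_z-m$.

Decompose $I$ according to the value of $\Gamma$, and apply Lemma \ref{dom} to each
term. The edges in $\Delta$ are treated as before, and the edges outside $\Gamma$
keep the function $k$. On the remaining edges we use
$\IF{s\ne0}e^{-(\gb-1/10)|s|}$. By \eqref{k1}, its norm is at most
$2\coth(\gb/2)/(e^{\gb-1/10}-1)$, which is less than $1/20$ for $\gb\ge4$. A
connected set of $j$ dual edges is traced by a walk of length $2j$, so there are at
most $C(j+R)^216^j$ possible relevant clusters of size $j$. Hence
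\[
\sum_\Gamma20^{-|\Gamma|}\le\exp\Bigl(C\sum_j(j+R)^2(4/5)^j\Bigr)<\infty\,,
\]
which proves \eqref{far}.
\end{proof}

\subsection*{Conclusion}
For any finite set $B$, the number $|\bnd B|$ is at least twice the total size of
the $d$ projections of $B$ onto the coordinate hyperplanes. Equality holds for
rectangular boxes and for the bent triple. Adding a point to such a set enlarges
some projection, except when $d=2$ and the point completes a bent triple to a
square. So all boxes are tight, and so is the bent triple when $d\ge3$. For these
sets, \eqref{lower} and Lemma \ref{spike} give, as $N\to\infty$,
\begin{equation}\label{two}
ce^{-\gb|\bnd B|h}\le\mu_N(\phi_B=0)\le\tilde\mu_N(\phi_B=0)\le Ce^{-\gb|\bnd B|h}\,.
\end{equation}
For $\bbS=\bbZ$ we used $\tilde\mu_N(\phi_B=0)\le\mu_N(\phi_B\le1)$.

Now let $d=2$, let $B$ be a bent triple, and let $B'=B\cup\{w\}$ be the square
containing it. We claim that \eqref{two} holds with an extra factor $1+h$ in both
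outer terms. By Lemma \ref{spike} for $B'$, the event $\{\phi_B\le1,\ \phi_w=j\}$ has
limiting probability at most $Ce^{-8\gb h}$ for each $j$. We sum this over
$j\le4h+1$. If $\phi_B\le1$ and $\phi_w>4h+1$, then two given edges have
$|\nabla_e\phi|>4h$. By Lemma \ref{dom} and \eqref{k1}, this has probability at most
$Ce^{-8\gb h}$. The upper bound follows.

For the lower bound, let $0\le j\le h$. Lemma \ref{spike} for a single site gives
$\mu_N((j-\phi_y)_+)\le C$ for large $N$, and hence $\mu_N(|\phi_y-j|)\le h-j+C$.
Since $\gl h\le C$, the bound \eqref{lower} for $B'$ gives
$\mu_N(\phi_B=0,\ \phi_w=j)\ge ce^{-8\gb h}$. Summing over $j$ proves the claim.

Connected sets of one, two and three sites have $|\bnd B|=2d$, $4d-2$ and $6d-4$. The
first two cases give \eqref{densities}. In particular $u\asymp e^{-(2d-2)\gb h}$, and
$\ell(u)\asymp1+h$ when $d=2$. Thus the means per site of $|A|$, $n_2(A)$ and
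$n_3(A)$ under $\tilde\mu_N$ are of order $\rho$, $\rho u$ and $\rho\,\ell(u)u^2$.
Dividing \eqref{sum} by $\rho N^d$ gives \eqref{state}.\qed

\section{Proof of Theorem \ref{scaling}}
We use the following result of Sheffield \cite[Chapters 6 and 8]{S}: the
real-valued SOS model without a wall has exactly one ergodic gradient Gibbs measure
with slope zero and finite specific free energy.

Take regular points tending to $(\gep_*,K_*,0)$. By Theorems \ref{main} and
\ref{eos}, we have $\rho\to0$, $h\to\infty$ and $\gl h\le C\rho h\to0$. At each point,
take a subsequential limit as $N\to\infty$ of the law of $\psi=\phi-h$. Lemma
\ref{dom} and \eqref{k3} imply $\mu_N((\sum J_e\nabla_e\phi)^2)\le C\sum J_e^2$ for
every flow $J$. Choosing $J=\nabla G*1_\Delta/|\Delta|$, we find that the average of
$\psi$ over $\Delta$ has second moment at most $C(1+R)^{2-d}$, for all $R\ge0$.

The laws of $\psi$ are therefore relatively compact. Any limit $P$ is translation
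invariant, and under $P$ the averages of $\psi$ over large boxes tend to $0$. Since
$h\to\infty$ and $\gl\to0$, the conditional laws in finite sets converge to those of
the model without a wall, locally uniformly in the boundary values. So $P$ is a
Gibbs measure for that model. The gradients of its ergodic components have slope
zero. They have finite specific free energy, because they are integrable and the
one-site conditional densities are bounded. By Sheffield's theorem, the law of
$\nabla\psi$ under $P$ is uniquely determined. Since the box averages tend to $0$,
so is $P$.

Let $B$ be tight, and let $Z_B(\psi)$ be the partition function in $B$ of the model
without a wall. Condition on the field outside $B$, and use Lemma \ref{spike} with
large $M$ to discard large boundary values of $\psi$. As $N\to\infty$ and then along
our sequence, we obtain
\[
e^{\gb|\bnd B|h}\mu_N(\phi_B=0)\longrightarrow
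\gep_*^{|B|}e^{K_*n_2(B)}\,E_P\Bigl(Z_B(\psi)^{-1}\prod_{e\in\bnd B}e^{-\gb\psi_{y_e}}\Bigr)\in(0,\infty)\,.
\]
Lemma \ref{spike} for triples, with $M=h$, shows that the sites with $d_x\ge3$
contribute $o(\rho u^2)$ per site to the mean of \eqref{D}. Hence there are
constants $c_1,c'>0$, independent of the sequence, such that
\begin{equation}\label{sharp}
\partial_Kf=(c_1+o(1))\rho u\,,\qquad
\gl=a\rho+b\,\partial_Kf+(c'+o(1))\rho u^2\,.
\end{equation}
As in Section 3, these relations extend to $\gl=0$ at the points where $F$ is
differentiable, with $o(1)\to0$ as $(\gep,K)\to(\gep_*,K_*)$.

Put $F_s(\tau,\sigma)=s^{-(p+2)}F(\gep_*e^{s^2\tau},K_*+s\sigma)$. In these variables
\[
a=-2d\gb\tau s^2+o(s^2)\,,\qquad b=-(4d-2)\gb\sigma s+o(s)\,,
\]
and \eqref{state} gives $u\le Cs$ locally uniformly in $(\tau,\sigma)$. The convex
functions $F_s$ thus have locally bounded gradients, and they vanish at the origin.
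Let $\Phi$ be a limit point as $s\downarrow0$. Define
\[
c_2=\frac{c'}{(2d-2)(p+2)\gb}\,,\qquad V(r)=\tau r^p+c_1\sigma r^{p+1}-c_2r^{p+2}\,.
\]
By \eqref{sharp}, for almost every $(\tau,\sigma)$ the limit $r$ of $u/s$ satisfies
\[
\nabla\Phi=(r^p,c_1r^{p+1})\,,\qquad rV'(r)=0\,.
\]

If $\tau>0$, then \eqref{state} forces $r>0$. So $r$ is the only positive critical
point of $V$, which is its maximizer. Thus $\Phi$ and $\max V$ have the same gradient
on $\{\tau>0\}$. Both vanish at the origin, so they agree on $\{\tau\ge0\}$. If
$\tau\le0$ and $\sigma\le0$, both vanish.

It remains to treat $\tau<0<\sigma$. Here $r$ is $0$ or one of the positive critical
points $r_-\le r_+$ of $V$. Fix $\sigma$ outside a null set. By convexity $r$ is
nondecreasing in $\tau$, whereas $r_-$ is strictly decreasing. So $r=r_-$ for at most
one $\tau$. There is therefore a $\tau_0$ such that, almost everywhere, $r=0$ below
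$\tau_0$ and $r=r_+$ above it. Integrating from $\tau=0$ gives $\Phi=V(r_+)$ on
$[\tau_0,0]$. On $(-\infty,\tau_0]$ the function $\Phi$ is constant, and by Theorem
\ref{main}(2) the constant is $0$. Since $V(r_+)$ is strictly increasing in $\tau$,
we conclude that $\Phi=\max V$ here too, and that $\tau_0=-c_1^2\sigma^2/(4c_2)$.

Finally, let $\tau_s=s^{-2}\log(\gep_w(K_*+s)/\gep_*)$. The function $F_s(\tau,1)$
vanishes for $\tau\le\tau_s$. By Theorem \ref{main}(2), it is at least
$c(\tau-\tau_s)$ for $\tau\ge\tau_s$. Hence $\tau_s\to-c_1^2/(4c_2)$.\qed

\begin{thebibliography}{99}
\bibitem{BL} K.~Binder and D.~P.~Landau, Wetting and layering in the
nearest-neighbor simple-cubic Ising lattice: a Monte Carlo investigation,
\emph{Phys. Rev. B} 37 (1988).
\bibitem{BFL} J.~Bricmont, J.-R.~Fontaine and J.~L.~Lebowitz, Surface tension,
percolation, and roughening, \emph{J. Stat. Phys.} 29 (1982).
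\bibitem{CV} P.~Caputo and Y.~Velenik, A note on wetting transition for gradient
fields, \emph{Stochastic Process. Appl.} 87 (2000).
\bibitem{Ch} J.~T.~Chalker, The pinning of an interface by a planar defect,
\emph{J. Phys. A} 15 (1982).
\bibitem{CGL} J.~Chen, R.~Gheissari and E.~Lubetzky, Critical wetting in the (2+1)D
Solid-On-Solid model, arXiv:2406.12040.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{GKP} T.~S.~Gunaratnam, D.~Krachun and C.~Panagiotis, Existence of a
tricritical point for the Blume--Capel model on $\bbZ^d$, \emph{Probab. Math. Phys.}
5 (2024).
\bibitem{HS} E.~H.~Hauge and M.~Schick, Continuous and first-order wetting
transition from the van der Waals theory of fluids, \emph{Phys. Rev. B} 27 (1983).
\bibitem{L} H.~Lacoin, Wetting and layering for Solid-on-Solid I: identification of
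the wetting point and critical behavior, \emph{Comm. Math. Phys.} 362 (2018);
arXiv:1703.06162.
\bibitem{NF} H.~Nakanishi and M.~E.~Fisher, Multicriticality of wetting, prewetting,
and surface transitions, \emph{Phys. Rev. Lett.} 49 (1982).
\bibitem{S} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005);
arXiv:math/0304049.
\bibitem{V} Y.~Velenik, Wetting of gradient fields: pathwise estimates,
\emph{Probab. Theory Related Fields} 143 (2009); arXiv:0706.1632.
\bibitem{WAI} X.-T.~Wu, D.~B.~Abraham and J.~O.~Indekeu, Apparent first-order wetting
and anomalous scaling in the two-dimensional Ising model, \emph{Phys. Rev. Lett.} 116
(2016), 046101.
\end{thebibliography}
\end{document}
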